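\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{prob}{Problem}
\newtheorem{lem}{Lemma}[section]
\newtheorem*{lemK}{Lemma K}
\newtheorem*{lemF}{Lemma F}

\theoremstyle{definition}
\newtheorem{defn}{Definition}

\theoremstyle{remark}
\newtheorem*{rem}{Remark}
\newtheorem*{rems}{Remarks}

\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\di}{\mathrm d}
\newcommand{\im}{\mathrm i}
\newcommand{\norm}[1]{\left\Vert#1\right\Vert}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title[Intermittency in a shell model]{Failure of Kolmogorov scaling for the Sabra shell model with weak phase noise}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
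Kolmogorov's 1941 scaling law is shown to fail for the Sabra shell model of turbulence once the phases of the modes are subjected to an arbitrarily weak noise. The noise leaves the energy of each mode unchanged and respects the scaling symmetries of the inviscid equations. For no $p>3$ does a bound $\E|u_n|^p\le Ck_n^{-p/3}$ hold uniformly in the viscosity. If such a bound holds for $p=3$, as the four-fifths law suggests, then the scaling exponents are anomalous at every higher order, $\zeta_p\le p/3-\delta(p-3)$ with $\delta>0$, and nearly all of the energy is dissipated during a vanishing fraction of the time.
\end{abstract}

\maketitle

\section{Introduction}

Shell models, in which a fluid velocity is replaced by one complex amplitude $u_n$ for each wave number $k_n$ in a geometric progression, were proposed \cite{Gledzer,OY} as a simple setting for the turbulent cascade of energy. Kolmogorov's theory \cite{K41} predicts that $\E|u_n|^p$ is of order $k_n^{-p/3}$ between the scale of the forcing and that of the viscosity. Simulations \cite{JPV,Sabra} show instead a power $k_n^{-\zeta_p}$ with $\zeta_p<p/3$ for $p>3$, much as in real fluids. This ``anomalous scaling'' is attributed to intermittency: the dissipation is believed to come in ever rarer and stronger bursts as it is resolved more finely \cite{K62,Frisch}. It is a long-standing problem to derive any of this from the equations of motion.

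This paper treats the problem for the Sabra model \cite{Sabra} with a weak random perturbation of the phases. Fix $\lambda>1$ and real numbers with $a_1+a_2+a_3=0$. The usual choice for three-dimensional turbulence is $\lambda=2$ and $(a_1,a_2,a_3)=(1,-\frac12,-\frac12)$. Let $k_n=\lambda^n$ and
\begin{equation}\label{eq:B}
B_n(u)=\im\left(a_1k_{n+1}\bar u_{n+1}u_{n+2}+a_2k_n\bar u_{n-1}u_{n+1}-a_3k_{n-1}u_{n-2}u_{n-1}\right).
\end{equation}
The equations of motion are
\begin{equation}\label{eq:model}
\di u_n=\left(B_n(u)-\nu k_n^2u_n\right)\di t+f_n\,\di\beta_n+\im\sigma\,(k_n|u_n|)^{1/2}\,u_n\circ\di W_n
\end{equation}
for $0\le n\le N$, with $u_n=0$ for all other $n$. Here $\nu>0$ is the viscosity and $0<\sigma\le1$. The $W_n$ are real Brownian motions and the $\beta_n$ are complex ones, with $\E|\beta_n(t)|^2=t$, all independent. Only the two largest scales are forced: $f_n=0$ for $n\ge2$ and $|f_0|^2+|f_1|^2=1$. The truncation $N\ge1$ is arbitrary and enters none of the estimates.

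With $\sigma=0$ this is the randomly forced Sabra model. The last term makes the phase of $u_n$ diffuse at $\sigma^2$ times the turnover frequency $k_n|u_n|$. It does not change $|u_n|$, so it neither supplies, removes nor transports energy, and it conserves helicity. It is also covariant under both scaling symmetries of the nonlinearity, $u_n(t)\mapsto\alpha u_n(\alpha t)$ and $u_n\mapsto\lambda u_{n+1}$. For small $\sigma$ it is therefore weak at every scale.

Stationary solutions of \eqref{eq:model} exist (see \S\ref{sec:energy}). Throughout, $u(t)$, $t\in\R$, is any one of them, and $\norm{\cdot}_p$ is the $L^p$ norm on the probability space. Constants $C,c>0$ depend only on $\lambda,a_1,a_2,a_3$. The first result is that Kolmogorov's law is false for this model.

\begin{thm}\label{thm:K41}
For every $p>3$ there is $\nu_p>0$, independent of $\sigma$ and $N$, such that for $\nu\le\nu_p$
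\begin{equation}
1+\max_n\,k_n^{1/3}\norm{u_n}_p\ \ge\ c\left(\sigma^2\ln\ln\frac1\nu\right)^{1/42}.
\end{equation}
\end{thm}

The order $p=3$ is special. Conservation of energy fixes a signed third moment to be of size $1/k_n$; this is the four-fifths law \eqref{eq:45} below. The absolute third moment is expected to have the same size, that is,
\begin{equation}\label{eq:K}
k_n\,\E|u_n|^3\le K\quad\text{for all }n,
\end{equation}
with $K\ge1$ independent of $\nu$. The main estimate of the paper says that normal scaling at order three forces anomalous scaling at every higher order.

\begin{thm}[Anomalous exponents]\label{thm:exponents}
Suppose that \eqref{eq:K} holds, and let $\delta=\exp(-CK^{14}/\sigma^2)$. Then
\begin{equation}
\E|u_n|^p\ \ge\ \left(cK^{-4/3}\right)^p\,k_n^{-p/3+\delta(p-3)}
\end{equation}
for all $p\ge3$ and all $n\ge2$ with $k_n\le cK^{-5}\nu^{-3/4}$.
\end{thm}

The cause of the anomaly is the one proposed in \cite{K62}. The rate of dissipation $D=2\nu\sum_nk_n^2|u_n|^2$ has mean one. Let
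\begin{equation}\label{eq:X}
s_l=2^{-l},\qquad X_l=\frac1{s_l}\int_{-s_l}^0D(t)\,\di t,\qquad X_l^+=\frac1{s_l}\int_0^{s_l}D(t)\,\di t .
\end{equation}

\begin{thm}[Concentration of the dissipation]\label{thm:diss}
Suppose that \eqref{eq:K} holds. Let $0<\eta\le\frac12$ and $\delta_\eta=\exp(-C(K/\eta)^{14}/\sigma^2)$. If $L\ge0$ and $s_L\ge C(K/\eta)^3\sqrt\nu$, then
\begin{equation}\label{eq:diss}
\E\left[X_L\,;\ X_L\le\tfrac\eta3\,s_L^{-\delta_\eta}\right]\ \le\ \eta .
\end{equation}
\end{thm}

By Markov's inequality, the complementary event has probability at most $3s_L^{\delta_\eta}/\eta$. Thus, at time resolution $s$, a fraction $1-\eta$ of the energy is dissipated in a fraction $O(s^{\delta_\eta})$ of the time.

\begin{rems}
(1) Up to constants, Theorems \ref{thm:exponents} and \ref{thm:diss} cover the whole inertial range, since $\nu^{-3/4}$ and $\sqrt\nu$ are the Kolmogorov wave number and time.

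(2) Theorem \ref{thm:K41} is unconditional, and it allows the noise to vanish with the viscosity as long as $\sigma^2\ln\ln(1/\nu)\to\infty$. The power law in Theorem \ref{thm:exponents} needs $K$ to stay bounded as $\nu\to0$, and that is not proved here. Nothing is proved for $\sigma=0$.
\end{rems}

\subsection{Sketch of the proof}
Theorems \ref{thm:K41} and \ref{thm:exponents} are deduced from Theorem \ref{thm:diss}. To prove the latter we show that, at most time scales, the dissipation has a definite chance of dropping by half from one time window to the next.

Suppose that an energy $\mu$ has been dissipated in the last $s$ units of time. Dimensional analysis points to a shell $n$ with $k_ns\sqrt\mu$ equal to a large constant. The shells beyond $n$ should store much less energy than $\mu$, while $s$ should be a bounded number of turnover times of $u_n$. If the flux through shell $n$ stops for a time $s$, the small scales will run out of energy to dissipate. The following definition records what is needed.

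\begin{defn}\label{def:good}
Fix $A\ge\max(8,\lambda^4)$ and let
\begin{equation}
E_j=\sum_{m\ge j}|u_m|^2,\qquad \mu_l=s_lX_l .
\end{equation}
The level $l$ is \emph{moderate} if $8/A\le X_l\le8^l$. In that case, let $n_l$ be the least integer $n$ with $k_ns_l\sqrt{\mu_l}\ge A$. A moderate level is \emph{good} if
\begin{equation}\label{eq:good}
E_j(0)\le\tfrac18\,\mu_l\,\lambda^{n_l-j}\qquad\text{for }0\le j\le n_l,
\end{equation}
and \emph{bad} otherwise.
\end{defn}

These notions depend only on the past, $\mathcal F_0=\sigma(u(t):t\le0)$. Two estimates drive the argument.

\begin{enumerate}
\item \emph{Bad levels carry little of the dissipation.} This is where the a priori bound enters.

\begin{lemK}
If \eqref{eq:K} holds, then for every $L\ge1$
\begin{equation}
\sum_{l=1}^L\E\left[X_l\,;\ l\text{ is bad}\right]\le\frac{CK}{A}\,(L+\ln A).
\end{equation}
\end{lemK}

\item \emph{At a good level the dissipation fluctuates.} This is where the noise enters.

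\begin{lemF}
If $s_l\ge CA^3\sqrt\nu$, then on the event that $l$ is good
\begin{equation}\label{eq:F}
\PP\left(X_l^+\le\tfrac12X_l\,\middle|\,\mathcal F_0\right)\ \ge\ q:=\exp\left(-CA^{14}/\sigma^2\right).
\end{equation}
\end{lemF}
\end{enumerate}

Lemma F comes from a change of measure which makes the phase of the single mode $u_{n_l}$ spin rapidly. The flux through that shell is linear in $u_{n_l}$, so it averages out. By scale invariance, the cost of the change of measure does not depend on $l$ or on the size of $X_l$.

Each fluctuation of this kind makes Jensen's inequality strict by a fixed amount. The gains add up over the levels, and a variable of mean one can accommodate them only by placing its mass on very large values. Here are the details.

\begin{proof}[Proof of Theorem \ref{thm:diss}]
Let $\theta=\eta/8$. Take $A$ to be a large constant times $K/\eta$, so that $8/A\le\theta$ and so that the bound in Lemma K is at most $\theta L/2$ whenever $L\ge\ln A$. With $C$ large enough, $\delta=\delta_\eta$ satisfies
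\begin{equation}\label{eq:delta}
\delta\le\tfrac12,\qquad \delta\ln A\le1,\qquad 32\,\delta\left(2+\ln\tfrac2\theta\right)\le\tfrac12q\theta .
\end{equation}
Put $M=4^{\delta L}$ and $m=\frac\eta3\sqrt M$, the threshold in \eqref{eq:diss}. If $\delta L\le1$, then $m\le\eta$ and there is nothing to prove. So let $\delta L>1$, which implies $L\ge\ln A$.

For $L/2<l\le L$ we have $M\le8^l$, so the level $l$ is moderate whenever $\theta\le X_l\le M$. Let $G_l$ be the event that $\theta\le X_l\le M$ and $l$ is good. By Lemma F, these events satisfy the hypothesis of Lemma \ref{lem:convex} in the appendix. Hence
\[
\sum_{L/2<l\le L}\E[X_l\,;G_l]\le\frac{32}q\ln\frac{2M}\theta\le\frac{32}q\,\delta L\left(2+\ln\frac2\theta\right)\le\frac{\theta L}2 .
\]
The bad levels add at most $\theta L/2$, by Lemma K. As there are at least $L/2$ terms, one of them has $\E[X_l\,;\theta\le X_l\le M]\le2\theta$. For this $l$ we get $\E[X_l\,;X_l\le M]\le3\theta$. By the monotonicity in Lemma \ref{lem:convex},
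\begin{multline*}
\E[X_L\,;X_L\le m]\le\E\min(X_L,m)\le\E\min(X_l,m)\\
\le3\theta+m\,\PP(X_l>M)\le\frac{3\eta}8+\frac mM\le\eta .\qedhere
\end{multline*}
\end{proof}

The energy identities and Lemma K are proved in \S\ref{sec:energy}, and Lemma F in \S\ref{sec:fluct}. In \S\ref{sec:structure} we pass from the dissipation to the moments of $u_n$. The appendix contains the convexity lemma just used.

\subsection{Earlier work and open problems}
The numerical and heuristic literature on shell models is reviewed in \cite{Biferale}. For the Sabra model with the usual parameters one finds, for instance, $\zeta_4\approx1.26$ \cite{Sabra}. Well-posedness and stationary statistics are studied in \cite{CLT,BBBF}. In the simpler dyadic model with constant forcing, the Kolmogorov steady state attracts the positive solutions \cite{CFP}; the randomly forced case is treated in \cite{FGV}. Mailybaev \cite{Hidden} has explained the anomalous exponents by a hidden scale invariance, conjectured to hold statistically. The noise in \eqref{eq:model} preserves the scaling symmetries on which that explanation rests.

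Anomalous exponents have been proved for nonlinear cascades that were built to be solvable. Examples are a tree model with unequal coefficients on the branches \cite{BM} and the model of \cite{Solvable}. For the linear problem of a passive scalar, they were computed perturbatively in \cite{GK}. They have recently been established in \cite{AS} for the weakly self-similar steady flows of \cite{ABK}. To our knowledge, no violation of Kolmogorov's law had been proved for the Sabra nonlinearity with the usual parameters, with or without a perturbation that is weak at all scales.

Several ideas used here are known in other settings. The pairing of an a priori moment bound with a lower bound on logarithmic fluctuations, obtained by local changes of measure, is Schenker's method for random band matrices \cite{Schenker}, where it is credited to Aizenman and traced to Dobrushin and Shlosman \cite{DS}. That fast phases suppress nonlinear transfer is familiar from rotating fluids \cite{BMN}. Lemma \ref{lem:convex} is a variant of the entropy argument showing that porous measures have less than full dimension \cite{Shmerkin}. The step from concentrated dissipation to anomalous exponents is classical phenomenology \cite{Frisch}, and was made rigorous for the Euler equations by De Rosa and Isett \cite{DRI}.

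Two questions are left open.

\begin{prob}
Prove \eqref{eq:K} for the usual parameters, uniformly in $\nu$, when $N$ is large enough to resolve the viscous scales.
\end{prob}

\begin{prob}
Obtain a lower bound on $\delta$ that survives as $\sigma\to0$. It would be enough to show that the chaotic motion of the unperturbed model supplies the fluctuations \eqref{eq:F}.
\end{prob}

\section{Energy balance}\label{sec:energy}

In It\^o form the last term of \eqref{eq:model} is
\begin{equation}\label{eq:ito}
\im\sigma(k_n|u_n|)^{1/2}u_n\,\di W_n-\tfrac12\sigma^2k_n|u_n|u_n\,\di t .
\end{equation}
Its coefficients are locally Lipschitz, and it contributes nothing to $\di|u_n|^2$. With $T_j=k_j\Im(\bar u_{j-1}\bar u_ju_{j+1})$, the nonlinearity contributes
\[
2\Re(\bar u_jB_j)=-2\left(a_1T_{j+1}+a_2T_j+a_3T_{j-1}\right).
\]
Summing over $j$ and using $a_1+a_2+a_3=0$, we obtain
\begin{equation}\label{eq:total}
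\di E_0=(1-D)\,\di t+2\Re\sum_{j=0,1}\bar u_jf_j\,\di\beta_j .
\end{equation}
For $n\ge2$, summing over $j\ge n$ gives the pathwise identity
\begin{equation}\label{eq:tail}
\frac{\di E_n}{\di t}=\Pi_n-D_n,\qquad D_n=2\nu\sum_{j\ge n}k_j^2|u_j|^2 .
\end{equation}
The flux $\Pi_n=2a_1T_n-2a_3T_{n-1}$ may be written as
\begin{equation}\label{eq:flux}
\Pi_n=2\Im(\bar u_nP_n),\qquad P_n=a_1k_n\bar u_{n-1}u_{n+1}+a_3k_{n-1}u_{n-2}u_{n-1}.
\end{equation}
It will be essential that \emph{$P_n$ does not involve $u_n$.}

Since $D\ge2\nu E_0$, eq.~\eqref{eq:total} shows that the drift of $E_0^m$ is at most $-2\nu mE_0^m+C_mE_0^{m-1}$ for each integer $m\ge1$. By the standard Lyapunov function argument, solutions are global, invariant measures exist, and every invariant measure has finite moments of all orders. Taking expectations in \eqref{eq:total} and \eqref{eq:tail} now gives $\E D=1$ and the four-fifths law
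\begin{equation}\label{eq:45}
\E\,\Pi_n=1-\E(D-D_n),\qquad n\ge2 .
\end{equation}

If \eqref{eq:K} holds, the inequalities of Minkowski and H\"older give
\begin{equation}\label{eq:norms}
\begin{gathered}
\norm{E_n}_{3/2}\le CK^{2/3}k_n^{-2/3},\qquad \norm{P_n}_{3/2}\le CK^{2/3}k_n^{1/3},\\
\norm{D-D_n}_{3/2}\le CK^{2/3}\nu k_n^{4/3}.
\end{gathered}
\end{equation}

\begin{proof}[Proof of Lemma K]
All energies are evaluated at time $0$. At a moderate level,
\[
A^{-1/2}s_l^{3/2}\le s_l\sqrt{\mu_l}\le1,
\]
so the definition of $n_l$ gives
\begin{equation}\label{eq:nl}
A\le k_{n_l}\le\lambda A^{3/2}s_l^{-3/2}.
\end{equation}
In particular $n_l\le n_*:=C(L+\ln A)$ for $l\le L$.

Suppose that $l$ is bad and write $n=n_l$. If \eqref{eq:good} fails at $j$, then
\[
k_jE_j^{3/2}\ \ge\ 8^{-3/2}\lambda^{(n-j)/2}\,k_n\mu_l^{3/2}\ \ge\ 8^{-3/2}\lambda^{(n-j)/2}AX_l .
\]
Consequently
\begin{equation}\label{eq:badbound}
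X_l\le\frac CA\sum_{j=0}^{n_l}\lambda^{-(n_l-j)/2}\,k_jE_j^{3/2}\qquad\text{if $l$ is bad.}
\end{equation}
The energy $\mu_l$ is non-increasing in $l$, so $s_l\sqrt{\mu_l}$ is at least halved when $l$ increases by one. Thus a given value of $n_l$ is shared by at most $1+\log_2\lambda$ levels. Summing \eqref{eq:badbound} over the bad levels $l\le L$ therefore gives at most $(C/A)\sum_{j\le n_*}k_jE_j^{3/2}$. Each term of this sum has expectation at most $CK$, by \eqref{eq:norms}.
\end{proof}

\section{Fluctuations}\label{sec:fluct}

This section is devoted to Lemma F. Condition on $\mathcal F_0$, suppose that $l$ is good, and write $s=s_l$, $\mu=\mu_l$ and $n=n_l$. These numbers and $u(0)$ are now fixed. By the Markov property, the future is the solution of \eqref{eq:model} started from $u(0)$. For the rest of the section, $\PP$ denotes the conditional probability.

\subsection{Rescaling}
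Let $v(t)=\mu^{-1/2}u(st)$ for $0\le t\le1$. After Brownian rescaling, $v$ solves \eqref{eq:model} \emph{with the same $\sigma$} and with wave numbers, viscosity and total forcing power
\[
\kappa_j=k_js\sqrt\mu,\qquad \hat\nu=\frac\nu{s\mu},\qquad \hat\varepsilon=\frac s\mu .
\]
From here on, $B_j$, $E_j$, $\Pi_j$, $P_j$, $D$, $D_j$ and $W_j$ refer to the rescaled system. Eqs.~\eqref{eq:total}--\eqref{eq:flux} remain valid, with $\hat\varepsilon-D$ as the drift in \eqref{eq:total}. Definition \ref{def:good} and \eqref{eq:nl} give
\begin{equation}\label{eq:data}
\begin{gathered}
A\le\kappa_n\le\lambda A,\qquad n\ge4,\qquad \hat\varepsilon\le\tfrac18\lambda^n,\qquad \hat\nu\le A\nu s^{-2},\\
E_j(0)\le\tfrac18\lambda^{n-j}\quad(0\le j\le n).
\end{gathered}
\end{equation}
By the choice of the constant in the hypothesis of Lemma F, we may assume that $\hat\nu A^4$ is as small as needed. The event to be estimated is
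\begin{equation}\label{eq:target}
\left\{X_l^+\le\tfrac12X_l\right\}=\left\{\int_0^1D\,\di t\le\tfrac12\right\}.
\end{equation}

\subsection{A bound on the amplitudes}
When the flux through shell $n$ is stopped, energy accumulates upstream. We need a bound on this accumulation that is insensitive to the change of measure. Such a bound holds path by path, because the shells far upstream are too slow to deliver much energy in unit time. Let
\[
\tau=\min\left(1,\ \inf\{t\ge0:E_0(t)\ge\lambda^n\}\right).
\]

\begin{lem}\label{lem:confine}
Almost surely, $E_j(t)\le CA^2\lambda^{n-j}$ for $0\le t\le\tau$ and $0\le j\le n$.
\end{lem}

\begin{proof}
Write $e_j=\lambda^{n-j}$, so that $\kappa_j\le\lambda A/e_j$. By \eqref{eq:flux} there is $C_0\ge1$ such that $|\Pi_j|\le C_0\kappa_jE_{j-2}^{3/2}$ for $j\ge2$. Put $R=(2C_0\lambda^{11/2}A)^2$. All bounds below refer to the interval $[0,\tau]$.

For $j=0,1$ we have $E_j\le E_0\le e_0\le\lambda e_j$. Suppose next that $j\ge2$, that $e_j\ge R$, and that $E_{j-2}\le\lambda e_{j-2}=\lambda^3e_j$. Integrating \eqref{eq:tail},
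\[
E_j\le\tfrac18e_j+C_0\,\frac{\lambda A}{e_j}\left(\lambda^3e_j\right)^{3/2}=e_j\left(\tfrac18+\tfrac12\sqrt{R/e_j}\right)\le e_j .
\]
Let $m$ be the largest index $m\le n$ for which $m\le1$ or $e_m\ge R$. By induction, $E_j\le\lambda e_j$ for all $j\le m$. If $m<j\le n$, then $e_m=\lambda e_{m+1}<\lambda R$, and so $E_j\le E_m\le\lambda^2R\le\lambda^2Re_j$.
\end{proof}

In particular, on $[0,\tau]$,
\begin{equation}\label{eq:amp}
|v_j|\le CA\quad\text{for all }j\ge n-4,\qquad |P_n|\le CA^3 .
\end{equation}
The lemma also shows that little energy is dissipated upstream of shell $n$:
\begin{equation}\label{eq:upstream}
D-D_n\le2\hat\nu\sum_{j<n}\kappa_j^2E_j\le C\hat\nu A^4\le\tfrac14 .
\end{equation}

\subsection{Stopping the flux}
Consider the event
\[
S=\left\{\tau=1\ \text{ and }\ \int_0^1\Pi_n\,\di t\le\tfrac18\right\}.
\]

\begin{lem}\label{lem:stop}
$\PP(S)\ge\exp(-CA^{14}/\sigma^2)$.
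\end{lem}

\begin{proof}
Let $\Omega,\rho>0$ be parameters, to be chosen below, and let $\chi(t)$ be the indicator of $\{|v_n(t)|\ge\rho\}$. Define
\[
h=\frac{\Omega\,\chi}{\sigma(\kappa_n|v_n|)^{1/2}},\qquad \Lambda=\exp\left(\int_0^1h\,\di W_n-\frac12\int_0^1h^2\,\di t\right),
\]
with $h=0$ where $\chi=0$. (If $n>N$, then $\Pi_n=0$ and $\Lambda=1$.) The process $h$ is adapted, and
\begin{equation}\label{eq:h}
h^2\le h_*^2:=\frac{\Omega^2}{\sigma^2A\rho}.
\end{equation}
By Girsanov's theorem, $\di\Q=\Lambda\,\di\PP$ is a probability measure equivalent to $\PP$. Under $\Q$ the equation for $v_n$ acquires the extra drift $\im\Omega\chi v_n$, and the other equations are unchanged.

First we estimate $\tau$. Eq.~\eqref{eq:total} does not involve $W_n$, so $E_0(t)+\hat\varepsilon(1-t)$ is a non-negative $\Q$-supermartingale on $[0,1]$. Its initial value is at most $\lambda^n/4$, by \eqref{eq:data}. The maximal inequality gives
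\begin{equation}\label{eq:tau}
\Q(\tau<1)\le\tfrac14 .
\end{equation}

Next we apply It\^o's formula to $Z=\bar v_nP_n$. This is a sum of two monomials with coefficients bounded by $CA$. Each monomial contains $\bar v_n$ and two other distinct modes among $n-2,n-1,n+1$. These modes are unforced, because $n\ge4$, and they are driven by independent Brownian motions, so no cross variations appear. By \eqref{eq:B}, \eqref{eq:ito} and \eqref{eq:amp}, up to time $\tau$ each of the four modes has diffusion coefficient at most $CA^2$ and drift at most $CA^3$, apart from the extra drift of $v_n$. Therefore
\begin{equation}\label{eq:Z}
\di Z=-\im\Omega\chi Z\,\di t+b\,\di t+\di Y,
\end{equation}
where $Y$ is a local $\Q$-martingale with $Y(0)=0$. On $[0,\tau]$ we have $|Z|\le CA^4$ and $|b|\le CA^6$, and $\E_\Q|Y(\tau)|^2\le CA^{10}$. \emph{These bounds do not depend on $\Omega$ or $\rho$.}

Since $\Re(-\im Z)=\frac12\Pi_n$, the real part of \eqref{eq:Z} reads
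\[
\frac\Omega2\int_0^\tau\chi\,\Pi_n\,\di t=\Re\left(Z(\tau)-Z(0)-\int_0^\tau b\,\di t-Y(\tau)\right).
\]
Where $\chi=0$ the flux is small anyway: $|\Pi_n|\le2\rho|P_n|\le CA^3\rho$. Thus
\[
\E_\Q\left|\int_0^\tau\Pi_n\,\di t\right|\le\frac{CA^6}\Omega+CA^3\rho .
\]
Take $\Omega=C_1A^6$ and $\rho=1/(C_1A^3)$, with $C_1$ so large that the right side is at most $1/32$. Markov's inequality and \eqref{eq:tau} then give $\Q(S)\ge\frac12$.

It remains to return to $\PP$. The variable $\Lambda^2\exp(-\int_0^1h^2\,\di t)$ is the final value of an exponential martingale, so $\E_\PP\Lambda^2\le\exp(h_*^2)$. By the Cauchy--Schwarz inequality,
\[
\tfrac14\le\Q(S)^2\le\PP(S)\exp(h_*^2).
\]
With our choice of parameters, \eqref{eq:h} gives $h_*^2=C_1^3A^{14}/\sigma^2$.
\end{proof}

\begin{proof}[Proof of Lemma F]
On $S$, eqs.~\eqref{eq:tail} and \eqref{eq:data} give
\[
\int_0^1D_n\,\di t\le E_n(0)+\int_0^1\Pi_n\,\di t\le\tfrac14 .
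\]
Adding \eqref{eq:upstream}, we see that $S$ is contained in the event \eqref{eq:target}. Now apply Lemma \ref{lem:stop}.
\end{proof}

\section{Structure functions}\label{sec:structure}

Energy that is dissipated in a burst must either have been stored at small scales or have just passed through the inertial range. The first possibility is limited by \eqref{eq:K}. Hence bursts of dissipation force large values of the flux, and so of $u_n$.

\begin{proof}[Proof of Theorem \ref{thm:exponents}]
Let $s=s_L$ be the dyadic time with $k_n^{-2/3}\le s<2k_n^{-2/3}$. If the constant in the condition $k_n\le cK^{-5}\nu^{-3/4}$ is small enough, then Theorem \ref{thm:diss} applies with $\eta=\frac12$, and \eqref{eq:norms} gives $\norm{D-D_n}_{3/2}\le\frac12$. Define $r\in[1,\frac32)$ and $y$ by
\[
\frac1r=\frac1p+\frac23,\qquad y=k_n^{1/3}\norm{u_n}_p .
\]

With $m=\frac16s^{-\delta_{1/2}}$, Theorem \ref{thm:diss} shows that
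\[
\E X_L^r\ge m^{r-1}\,\E[X_L\,;X_L>m]\ge\tfrac12m^{r-1}.
\]
Since $1-\frac1r=\frac13(1-\frac3p)$, it follows that
\begin{equation}\label{eq:lower}
\norm{X_L}_r\ge c\,k_n^{\delta(1-3/p)}\qquad\text{for any }0<\delta\le\tfrac29\delta_{1/2}.
\end{equation}

For an upper bound, integrate \eqref{eq:tail} over $[-s,0]$:
\[
sX_L\le E_n(-s)+\int_{-s}^0\left(|\Pi_n|+D-D_n\right)\di t .
\]
By \eqref{eq:flux}, \eqref{eq:norms} and H\"older's inequality,
\begin{equation}\label{eq:Pi}
\norm{\Pi_n}_r\le2\norm{u_n}_p\norm{P_n}_{3/2}\le CK^{2/3}y .
\end{equation}
As $r\le\frac32$, stationarity and \eqref{eq:norms} now give $\norm{X_L}_r\le CK^{2/3}(1+y)$.

Finally, $\E\,\Pi_n\ge\frac12$ by \eqref{eq:45}, so \eqref{eq:Pi} implies $1\le CK^{2/3}y$. Hence $\norm{X_L}_r\le CK^{4/3}y$. Comparison with \eqref{eq:lower} yields
\begin{equation}\label{eq:final}
k_n^{1/3}\norm{u_n}_p\ge cK^{-4/3}k_n^{\delta(1-3/p)},
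\end{equation}
whose $p$-th power is the assertion.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:K41}]
Let $M=1+\max_nk_n^{1/3}\norm{u_n}_p$ and $\ell=\ln(1/\nu)$. Then \eqref{eq:K} holds with $K=M^3$, and Theorem \ref{thm:exponents} applies with $\delta=\exp(-CM^{42}/\sigma^2)$, where we may take $C\ge1$.

Suppose that $CM^{42}/\sigma^2\le\frac12\ln\ell$. Then $\delta\ge\ell^{-1/2}$ and $M\le\ln\ell$. For small $\nu$ there is thus an $n\ge2$ with $\nu^{-1/2}\le k_n\le cK^{-5}\nu^{-3/4}$. For this $n$, eq.~\eqref{eq:final} gives
\[
(\ln\ell)^5\ \ge\ M^5\ \ge\ c\exp\left(\tfrac12\left(1-\tfrac3p\right)\sqrt\ell\right).
\]
This is impossible once $\nu$ is below a threshold that does not depend on $\sigma$ or $N$.
\end{proof}

\begin{rem}
The form \eqref{eq:B} was used only through a local quadratic bound on $B_n$, conservation of energy, and the structure of the flux \eqref{eq:flux}. The GOY model \cite{Gledzer,OY},
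\[
B_n(u)=\im\left(a_1k_{n+1}\bar u_{n+1}\bar u_{n+2}+a_2k_n\bar u_{n-1}\bar u_{n+1}+a_3k_{n-1}\bar u_{n-2}\bar u_{n-1}\right),
\]
has the same properties, with $P_n=a_1k_n\bar u_{n-1}\bar u_{n+1}-a_3k_{n-1}\bar u_{n-2}\bar u_{n-1}$. All three theorems hold for it with the same proofs.
\end{rem}

\appendix

\section{A lemma on stationary averages}

The following lemma bounds the number of scales at which the averages of a stationary process can fluctuate while remaining in a fixed range. No independence between the scales is required.

\begin{lem}\label{lem:convex}
Let $D(t)\ge0$ be a continuous stationary process of mean one, and define $X_l$ and $X_l^+$ by \eqref{eq:X}. Then $\E\min(X_l,m)$ is non-increasing in $l$ for each $m>0$.

Moreover, let $0<\theta\le M$ and $q>0$. Suppose that events $G_l\subset\{\theta\le X_l\le M\}$ are given for $l$ in a finite set $J$ of positive integers, and that
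\[
\E\left[X_l\,;\ G_l\cap\{X_l^+\le\tfrac12X_l\}\right]\ge q\,\E[X_l\,;G_l].
\]
Then
\[
\sum_{l\in J}\E[X_l\,;G_l]\le\frac{32}q\ln\frac{2M}\theta .
\]
\end{lem}

\begin{proof}
By stationarity, $X_l^+$ has the law of $X_l$, and $\frac12(X_l+X_l^+)$ has the law of $X_{l-1}$. So for a convex Lipschitz function $\varphi$ on $[0,\infty)$,
\begin{equation}\label{eq:gap}
\E\varphi(X_l)-\E\varphi(X_{l-1})=\E\,g(X_l,X_l^+)\ge0,
\end{equation}
where
\[
g(x,y)=\frac{\varphi(x)+\varphi(y)}2-\varphi\left(\frac{x+y}2\right).
\]
The choice $\varphi(x)=-\min(x,m)$ proves the first claim.

For the second, let $\varphi(0)=\varphi'(0)=0$, with $\varphi''(x)=1/x$ on $[\theta/2,M]$ and $\varphi''=0$ elsewhere. Then $0\le\varphi(x)\le x\ln(2M/\theta)$. Hence the increments \eqref{eq:gap} sum to at most $\ln(2M/\theta)$.

By convexity, $g(x,y)$ is non-increasing in $y$ on $[0,x]$. If $\theta\le x\le M$, then $\varphi''\ge1/x$ on $[x/2,x]$, and so for $y\le x/2$
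\[
g(x,y)\ge g(x,x/2)\ge\frac1{8x}\left(\frac x2\right)^2=\frac x{32}.
\]
Thus the increment \eqref{eq:gap} is at least $\frac q{32}\E[X_l\,;G_l]$ for each $l\in J$.
\end{proof}

\end{document}
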